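\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sh}{\mathbin{\#}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{Transport maps between free semicircular systems\\ of different sizes}
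\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the $\mathrm C^*$-algebra generated by $d$ free semicircular variables is the same for all $d\in\{2,3,\dots,\infty\}$. This is the $\mathrm C^*$-algebraic form of the free group factor isomorphism problem, and it strengthens the recent solution of that problem. More generally, the reduced free product of any two separable tracial $\mathrm C^*$-algebras containing Haar unitaries is unchanged when countably many free semicircular variables are adjoined. As consequences, we identify all reduced free powers of the Jiang--Su algebra and obtain asymptotically invertible transport maps between GUE tuples of different lengths. The proof constructs a trace-preserving flow that barely moves the two free factors, yet rotates an element of their free product onto a new semicircular variable, with all errors controlled in operator norm.
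\end{abstract}

\tableofcontents

\section{Introduction}

For $1\le d\le\infty$, let $\cS_d=\mathrm C^*(s_1,s_2,\dots)$ denote the unital $\mathrm C^*$-algebra generated by $d$ free semicircular variables. Equivalently, $\cS_d$ is the reduced free product of $d$ copies of $C([0,1])$ with Lebesgue measure. It describes the large-$N$ limit of $d$ independent GUE matrices, operator norms included \cite{HT}, and its weak closure is the free group factor $L(\mathbb F_d)$ \cite{VDN}. We ask whether $\cS_d$ remembers $d$.

For the reduced group algebras $\mathrm C^*_r(\mathbb F_d)$ the answer is yes, because Pimsner and Voiculescu \cite{PV} showed that $K_1(\mathrm C^*_r(\mathbb F_d))=\mathbb Z^d$. The algebras $\cS_d$ with $d\ge2$, on the other hand, share their standard invariants:
\begin{enumerate}
\item They are simple, have a unique trace, and have stable rank one. See \cite{Avi,DHR}.
\item They have $K_0=\mathbb Z$ and $K_1=0$. See \cite{Ger}.
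\item They have strict comparison. See \cite{Rob,HKR}.
\end{enumerate}
They are not nuclear, so the classification theory of $\mathrm C^*$-algebras does not apply. By uniqueness of the trace, an isomorphism $\cS_d\cong\cS_{d'}$ extends to an isomorphism $L(\mathbb F_d)\cong L(\mathbb F_{d'})$. The existence of the latter was a long-standing problem, which OpenAI \cite{OAI} solved affirmatively in September 2026. That theorem does not decide the $\mathrm C^*$ question, as the example of $\mathrm C^*_r(\mathbb F_d)$ shows. To our knowledge, no two of the algebras $\cS_d$, $2\le d\le\infty$, were known to be isomorphic. Our first theorem settles the question.

\begin{theorem}[Isomorphism of the semicircular algebras]\label{thm:semi}
The $\mathrm C^*$-algebras $\cS_d$, $2\le d\le\infty$, are all isomorphic. More precisely, for every $\eps>0$ there is a unitary $u\in\cS_d$ with $\norm{u-1}\le\eps$ such that $us_1u^*$ and $s_2$ are free semicircular variables that generate $\cS_d$.
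\end{theorem}

Our method is related to free transport. Guionnet and Shlyakhtenko \cite{GS} proved that free Gibbs laws in $d$ variables that are close to the semicircular law generate $\cS_d$, and the theory was developed further in \cite{DGS,JLS}. Jekel, Nikitopoulos and Parraud \cite{JNP} recently studied transport between multimatrix models. Their maps are flows of noncommutative vector fields. The field is found by solving a linear equation that prescribes its divergence, and its derivatives are estimated in tensor norms strong enough to give conclusions in operator norm. All of these works keep the number of variables fixed. We also use flows controlled in operator norm, but we choose the divergence so that the law does not change, and we use the remaining freedom to hide one variable inside the others.

Theorem \ref{thm:semi} is a special case of our main result. Throughout, a \emph{tracial $\mathrm C^*$-algebra} is a separable unital $\mathrm C^*$-algebra with a specified faithful tracial state, and $*$ is the reduced free product.

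\begin{theorem}[Free absorption]\label{thm:main}
Let $B_1$ and $B_2$ be tracial $\mathrm C^*$-algebras, each containing a Haar unitary. Let $1\le n\le\infty$ and $M=B_1*B_2*\cS_n$. For every $\eps>0$ there is a unitary $u\in M$ with $\norm{u-1}\le\eps$ such that $uB_1u^*$ and $B_2$ are free and generate $M$ as a $\mathrm C^*$-algebra. In particular, there is a trace-preserving isomorphism
\[
B_1*B_2\;\cong\;B_1*B_2*\cS_n .
\]
\end{theorem}

By a theorem of Thiel \cite{Thi}, the hypothesis says exactly that the two traces are diffuse. No nuclearity or exactness is required. For example, $\mathrm C^*_r(G_1*G_2)\cong \mathrm C^*_r(G_1*G_2)*\cS_\infty$ for all countably infinite groups $G_1,G_2$, and so $\mathrm C^*_r(\mathbb F_d)\cong\mathrm C^*_r(\mathbb F_d)*\cS_\infty$ for $d\ge2$. By \cite{PV}, the theorem would be false with free Haar unitaries in place of the semicircular variables. For II$_1$ factors, the corresponding absorption property was related to the free group factor problem by Dykema and R\u adulescu \cite{DR}.

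Here is the idea of the proof. Let $S$ be a semicircular variable free from $B=B_1*B_2$. To a self-adjoint tensor $\eta=\sum_j p_j\otimes q_j$ over $B$ we attach the vector field
\[
\delta(c)=i\Big[\sum_jp_jSq_j,\,c\Big]\quad(c\in B_1),\qquad \delta|_{B_2}=0,\qquad \delta(S)=-\dv\eta .
\]
The velocity of $S$ is chosen so that the flow preserves the trace. Take $x=wyw^*$, where $y\in B_2$ is semicircular and $w$ is a long word in two Haar unitaries. We build $\eta$ as a product of two tensors. The first is very small, but the length of $w$ amplifies it, so that on $x$ it acts almost like the commutator with $S$. The second approximately inverts the commutator with $x$. Hence $\delta(x)\approx S$. The divergence of the product turns out to be close to the Hilbert transform of the semicircle law evaluated at $x$, and this transform is the identity function. Hence $\delta(S)\approx-x$. The flow is therefore nearly a rotation in the $(x,S)$-plane, and a quarter turn carries $x$ close to $S$.

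To state the consequences, let $\cZ$ be the Jiang--Su algebra. Let $\cU_d$ be the universal unital $\mathrm C^*$-algebra generated by $d$ self-adjoint elements of norm at most $3$. Its elements are the uniform limits of noncommutative polynomials on that ball, and they can be evaluated on matrices.

\begin{theorem}\label{thm:cor}
\begin{enumerate}
\item[(i)] For $2\le d\le\infty$, the reduced free power $\cZ^{*d}$ is isomorphic to $\cS_2$. Moreover, $B_1*B_2*\cZ\cong B_1*B_2$ for $B_1,B_2$ as in Theorem \ref{thm:main}.
\item[(ii)] Let $2\le d,d'<\infty$, and let $X^N$ be a $d$-tuple of independent GUE matrices. There are tuples $T\in(\cU_d)^{d'}$ and $T'\in(\cU_{d'})^{d}$ of self-adjoint elements of norm at most $2$ such that, almost surely, $T(X^N)$ converges strongly to $d'$ free semicircular variables and
\[
\max_{1\le j\le d}\norm{T'_j(T(X^N))-X^N_j}\longrightarrow0 .
\]
\end{enumerate}
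\end{theorem}

The following earlier work is closest to ours. The first two items are described from memory, and none of our proofs relies on them.
\begin{itemize}
\item The proof in \cite{OAI} moves free Haar unitaries along fields of the form $\sum_gh(g)\,gSg^{-1}$, where $S$ is a logarithm of one more Haar unitary. It chooses $h$ by approximately inverting the Fox derivative of a long word $w$, so that the flow multiplies $w$ by $e^{iS}$. A Nielsen move and an iteration finish the argument. We owe to that work the tensors of Lemma \ref{lem:group}, the idea of Proposition \ref{prop:word}, and the plan of absorbing a generator by successive small perturbations. The logarithm and the Nielsen move cannot be combined inside a $\mathrm C^*$-algebra. Their replacement by the rotation of Proposition \ref{prop:rot}, in which $S$ itself moves, is the main new step here. We must also work with only two generators, since no amplification is available.
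\item Hirshberg and Phillips \cite{HP} proved absorption theorems for \emph{infinite} reduced free products, including $\cZ^{*\infty}\cong\cS_\infty$. The case $d=\infty$ of Theorem \ref{thm:cor}(i), and the isomorphism \eqref{eq:Z} used in its proof, are theirs. In their setting one can always conjugate inside a part of the free product that has not yet been used. A finite free product has no such part.
\item The liberation derivation and the exponentiation of trace-preserving derivations are due to Voiculescu \cite{V6,Vcyc}. Deformations obtained by inserting a free semicircular variable into a derivation appear in \cite{Shl09}.
\end{itemize}

We use Haar unitaries in both factors in an essential way, and we leave open the case of traces that are not diffuse. The remaining sections proceed as follows:
\begin{itemize}
\item \S\ref{sec:def} collects background from free probability.
\item \S\ref{sec:der} introduces a norm on tensors and computes divergences.
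\item \S\ref{sec:eq} approximately solves a linear equation in the group algebra of $\mathbb F_2$.
\item \S\ref{sec:transport} constructs the flows and proves Theorem \ref{thm:main}.
\item \S\ref{sec:cor} deduces Theorems \ref{thm:semi} and \ref{thm:cor}.
\end{itemize}

\section{Standard definitions}\label{sec:def}

\subsection{Free probability}

General references are \cite{VDN,NS}. All traces are denoted by $\tau$, and $\norm z_p=\tau(|z|^p)^{1/p}$. Unital subalgebras are \emph{free} if every alternating product of trace-zero elements has trace zero. The reduced free product of tracial $\mathrm C^*$-algebras is again one, faithfulness of the trace being proved in \cite{Dyk}. The $*$-subalgebra generated by the factors is their algebraic unital free product. Thus homomorphisms and derivations on it may be prescribed factor by factor.

\begin{lemma}\label{lem:iso}
Let $\pi,\pi'$ be unital $*$-homomorphisms from a $*$-algebra into tracial $\mathrm C^*$-algebras, with $\tau\circ\pi=\tau\circ\pi'$. Then $\pi(Q)\mapsto\pi'(Q)$ extends to a trace-preserving isomorphism between the closures of their ranges.
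\end{lemma}

\begin{proof}
For a faithful trace, $\norm z=\lim_{k}\tau((z^*z)^k)^{1/2k}$. Hence $\norm{\pi(Q)}=\norm{\pi'(Q)}$.
\end{proof}

In particular, a trace-preserving automorphism of one free factor extends to the free product, acting as the identity on the other factors.

A unitary $a$ is a \emph{Haar unitary} if $\tau(a^k)=0$ for $k\ne0$. A self-adjoint element is \emph{semicircular} if its law is $d\sigma(t)=\frac1{2\pi}\sqrt{4-t^2}\,dt$ on $[-2,2]$. Let $F_\sigma$ be the distribution function of $\sigma$. If $s$ is semicircular, then $e^{2\pi iF_\sigma(s)}$ is a Haar unitary. If $a$ is a Haar unitary and $F$ is the distribution function of $a+a^*$, then $F_\sigma^{-1}\circ F$ is continuous on $[-2,2]$ and sends $a+a^*$ to a semicircular element. So a tracial $\mathrm C^*$-algebra contains one kind of element if and only if it contains the other.

\subsection{A free semicircular variable}

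Let $B$ be a tracial $\mathrm C^*$-algebra and let $S$ be a semicircular variable free from $B$. On the algebra generated by $B$ and $S$, let $\partial_S$ be the free difference quotient, that is, the derivation with $\partial_SS=1\otimes1$ and $\partial_S|_B=0$. The Schwinger--Dyson equation \cite{V5} reads
\begin{equation}\label{eq:SD}
\tau(SQ)=\tau\otimes\tau(\partial_SQ).
\end{equation}

We also use the Fock model \cite{Shl99}. Let $B$ act on the first leg of $\bigoplus_{k\ge1}L^2(B)^{\otimes k}$, and put $\ell\zeta=1\otimes\zeta$. Then
\begin{equation}\label{eq:ell}
\ell^*c\,\ell=\tau(c)1\qquad(c\in B).
\end{equation}
In the vector state given by $1\in L^2(B)$, the operator $\ell+\ell^*$ is semicircular and free from $B$. By the norm formula in the proof of Lemma \ref{lem:iso}, the norm of a polynomial in $B$ and $S$ is at most the norm of the same polynomial in $B$ and $\ell+\ell^*$.

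\section{Noncommutative tensors and derivatives}\label{sec:der}

\subsection{A norm on tensors}

All tensor products in this section are algebraic. We use the operations
\[
c(p\otimes q)c'=cp\otimes qc',\qquad(p\otimes q)\sh z=pzq,\qquad(p\otimes q)\sh(p'\otimes q')=pp'\otimes q'q,
\]
and the conjugate-linear involution $(p\otimes q)^\dagger=q^*\otimes p^*$. They satisfy
\[
(cTc')\sh T'=c(T\sh T')c',\qquad (T\sh T')^\dagger=T^\dagger\sh T'^\dagger,\qquad (T\sh z)^*=T^\dagger\sh z^* .
\]

\begin{definition}
For $T\in B\otimes B$, put $\norm T_\#=\max\{\norm{T\sh\ell},\norm{T\sh\ell^*}\}$.
\end{definition}

If $T=\sum_jp_j\otimes q_j$, then \eqref{eq:ell} gives
\begin{equation}\label{eq:col}
\norm{T\sh\ell}^2=\Big\lVert\sum_{j,l}\tau(p_j^*p_l)\,q_j^*q_l\Big\rVert,\qquad \norm{T\sh\ell^*}=\norm{T^\dagger\sh\ell}.
\end{equation}

\begin{lemma}\label{lem:norm}
Let $T\in B\otimes B$ and $p,q\in B$.
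\begin{enumerate}
\item[(i)] Both $\norm{pTq}_\#$ and $\norm{T\sh(p\otimes q)}_\#$ are at most $\norm p\norm q\norm T_\#$.
\item[(ii)] Both $\norm{(\tau\otimes\id)T}$ and $\norm{(\id\otimes\tau)T}$ are at most $\norm T_\#$.
\item[(iii)] $\norm{T\sh S}\le2\norm T_\#$.
\item[(iv)] Let $x\in B$ be semicircular, let $\kappa(s,t)=\sum_jp_j(s)q_j(t)$ be a polynomial with $|\kappa(s,t)|=|\kappa(t,s)|$ for real $s,t$, and let $T=\sum_jp_j(x)\otimes q_j(x)$. Then
\[
\norm T_\#^2=\sup_{|s|\le2}\int|\kappa(s,t)|^2\,d\sigma(t).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The first bound in (i) is immediate. For the second, write $T=\sum_jp_j\otimes q_j$. Since $\norm{zp}_2\le\norm z_2\norm p$, the Gram matrix of $(p_jp)_j$ is at most $\norm p^2$ times that of $(p_j)_j$. Hence, as matrices over $B$,
\[
\big[\tau((p_jp)^*p_lp)\,q^*q\big]_{j,l}\le\norm p^2\norm q^2\big[\tau(p_j^*p_l)1\big]_{j,l}.
\]
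Multiply by the row $(q_j^*)$ and the column $(q_l)$ and use \eqref{eq:col}. This gives the bound for $\ell$, and applying it to $T^\dagger$ gives the bound for $\ell^*$.

For (ii), note that $(\tau\otimes\id)T=\ell^*(T\sh\ell)$ and $(\id\otimes\tau)T=(T\sh\ell^*)\ell$. Part (iii) follows from the Fock model, and (iv) follows from \eqref{eq:col}.
\end{proof}

\subsection{Derivations and their divergences}\label{sec:setting}

From here through \S\ref{sec:rot}, we fix $B_1,B_2$ as in Theorem \ref{thm:main} and put
\[
B=B_1*B_2,\qquad M=B*\mathrm C^*(S).
\]
Let $\cB$ be the $*$-algebra generated by $B_1$ and $B_2$, and let $\cM$ be the $*$-algebra generated by $\cB$ and $S$.

\begin{definition}
For $\eta\in\cB\otimes\cB$, let $\theta_\eta\colon\cM\to\cM\otimes\cM$ be the derivation with
\[
\theta_\eta(c)=i(\eta c-c\eta)\quad(c\in B_1),\qquad\theta_\eta|_{B_2}=0,\qquad\theta_\eta(S)=0 .
\]
We write $\dv\eta=\xi$ if $\xi\in\cB$ and
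\begin{equation}\label{eq:div}
\tau\otimes\tau(\theta_\eta(Q))=\tau(\xi Q)\qquad\text{for all }Q\in\cM .
\end{equation}
\end{definition}

The element $\xi$ is unique if it exists, and it depends linearly on $\eta$. Checking on generators, we see that $\theta_\eta(\cB)\subset\cB\otimes\cB$ and
\begin{equation}\label{eq:mult}
\theta_{\eta\sh\eta'}(Q)=\theta_\eta(Q)\sh\eta'.
\end{equation}

\begin{lemma}\label{lem:div}
\begin{enumerate}
\item[(i)] $\dv(1\otimes1)=0$.
\item[(ii)] If $\dv\eta=0$ and $p,q\in\cB$, then
\[
\dv\big(\eta\sh(p\otimes q)\big)=-q\,(\tau\otimes\id)(\theta_\eta(p))-(\id\otimes\tau)(\theta_\eta(q))\,p .
\]
In particular, every element of $\cB\otimes\cB$ has a divergence.
\item[(iii)] If $\eta=\eta^\dagger$, then $\dv\eta$ is self-adjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The algebra $B_1$ is free from the algebra generated by $B_2$ and $S$. So $\cM$ is spanned by $1$ and the alternating products $Q=c_1\cdots c_k$ of trace-zero elements of these two algebras. For such a product,
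\[
\theta_{1\otimes1}(Q)=i\sum_{j:\,c_j\in B_1}\big(c_1\cdots c_{j-1}\otimes c_j\cdots c_k-c_1\cdots c_j\otimes c_{j+1}\cdots c_k\big).
\]
In every term, at least one leg is a nonempty alternating product, and so has trace zero.

(ii) By \eqref{eq:mult} and traciality, $\tau\otimes\tau(\theta_{\eta\sh(p\otimes q)}(Q))=\tau\otimes\tau(p\,\theta_\eta(Q)\,q)$. Since $\tau\otimes\tau(\theta_\eta(pQq))=0$, the Leibniz rule shows that this equals
\[
-\tau\otimes\tau\big(\theta_\eta(p)Qq\big)-\tau\otimes\tau\big(pQ\theta_\eta(q)\big)
=-\tau\big(q\,(\tau\otimes\id)(\theta_\eta(p))\,Q\big)-\tau\big((\id\otimes\tau)(\theta_\eta(q))\,pQ\big).
\]
For the last assertion, take $\eta=1\otimes1$ and use linearity.

(iii) We have $\theta_\eta(Q^*)=\theta_\eta(Q)^\dagger$, as one checks on generators. Taking complex conjugates in \eqref{eq:div} shows that $\xi^*$ satisfies \eqref{eq:div} as well.
\end{proof}

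\subsection{An important example}

Fix Haar unitaries $a\in B_1$ and $b\in B_2$. They generate a free group $\Gamma\cong\mathbb F_2$, and $\tau(g)=0$ for $g\in\Gamma\setminus\{1\}$. We regard the real group algebra $\R\Gamma$ as a subset of $\cB$. For $h=\sum_gh(g)g\in\R\Gamma$, put
\[
\eta_h=\sum_gh(g)\,g\otimes g^{-1}.
\]
Let $D\colon\Gamma\to\R\Gamma$ be the cocycle determined by
\[
D(a)=1-a,\qquad D(b)=0,\qquad D(gg')=D(g)+gD(g').
\]

\begin{lemma}\label{lem:group}
For $h\in\R\Gamma$ and $g\in\Gamma$,
\[
\eta_h^\dagger=\eta_h,\qquad\norm{\eta_h}_\#=\norm h_2,\qquad\theta_{\eta_h}(g)=i\,\eta_{D(g)h}\,g,\qquad\dv\eta_h=0 .
\]
\end{lemma}

\begin{proof}
The first identity holds because $h$ is real. The second follows from \eqref{eq:col}, since $\Gamma$ is orthonormal. The third holds for $g=a,b$, and it passes to products and inverses because $g\eta_hg^{-1}=\eta_{gh}$.

By linearity, it remains to show that $\dv(g\otimes g^{-1})=0$. Put $\theta=\theta_{1\otimes1}$ and $f=D(g)$. Then
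\[
\theta(g)=i\sum_{r\in\Gamma}f(r)\,r\otimes r^{-1}g,\qquad\theta(g^{-1})=-g^{-1}\theta(g)g^{-1}=-i\sum_{r\in\Gamma}f(r)\,g^{-1}r\otimes r^{-1}.
\]
Thus $(\tau\otimes\id)\theta(g)=if(1)g$ and $(\id\otimes\tau)\theta(g^{-1})=-if(1)g^{-1}$. Lemma \ref{lem:div} now gives $\dv(g\otimes g^{-1})=-if(1)+if(1)=0$.
\end{proof}

\section{Analysis of a key linear equation}\label{sec:eq}

We need a small approximate solution $h$ of the equation $D(w)h=1$, where we are free to choose the word $w$.

\subsection{A central limit theorem for prefixes}

For $m\ge2$, define $n_1,\dots,n_m$ by $n_1+\dots+n_j=(m+1)^j$. These are distinct positive integers. Put
\[
w_m=b^{n_1}a\,b^{n_2}a\cdots b^{n_m}a,\qquad v_j=b^{n_1}a\cdots b^{n_{j-1}}a\,b^{n_j},\qquad A_m=\sum_{j=1}^mv_j .
\]
The cocycle identity gives
\begin{equation}\label{eq:Dw}
D(w_m)=A_m(1-a).
\end{equation}
The elements $v_j$ are not free, but their sum behaves as if they were.

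\begin{lemma}\label{lem:clt}
As $m\to\infty$, the law $\mu_m$ of $A_mA_m^*/m$ converges, in moments and weakly, to the Marchenko--Pastur law $\mu$ of parameter one. In particular, $\mu(\{0\})=0$ and $\norm{A_m}_4^4/m^2\to2$.
\end{lemma}

\begin{proof}
Fix $k$ and let $m\ge k$. The moment $\tau((A_mA_m^*)^k)$ counts the tuples $(i_1,j_1,\dots,i_k,j_k)$ in $\{1,\dots,m\}^{2k}$ such that
\begin{equation}\label{eq:rel}
v_{i_1}v_{j_1}^{-1}\cdots v_{i_k}v_{j_k}^{-1}=1 .
\end{equation}
We compare this count with the one in which $v_1,\dots,v_m$ are replaced by free generators $V_1,\dots,V_m$ of a free group.

Call a tuple \emph{balanced} if the multisets $\{i_1,\dots,i_k\}$ and $\{j_1,\dots,j_k\}$ agree. In both counts every solution is balanced. For the $V_j$ this follows by abelianizing. For the $v_j$, the total exponent of $b$ gives $\sum_l(m+1)^{i_l}=\sum_l(m+1)^{j_l}$, and expansions in base $m+1$ are unique. Only $O_k(m^{k-1})$ balanced tuples contain two consecutive integers.

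Consider any other balanced tuple, and let $r_0<r_1<\dots<r_p$ be its distinct entries. Since $r_l-r_{l-1}\ge2$, we can write
\[
z_l:=v_{r_{l-1}}^{-1}v_{r_l}=a\,b^{\alpha_l}\,c_l\,b^{\beta_l},\qquad\alpha_l=n_{r_{l-1}+1},\quad\beta_l=n_{r_l},
\]
where $c_l$ is a positive word that begins and ends with $a$. In a reduced word in the $z_l^{\pm1}$, the part between two successive factors $c_l^{\pm1}$ and $c_{l'}^{\pm1}$ is one of
\[
b^{\beta_l}a\,b^{\alpha_{l'}},\qquad b^{-\alpha_l}a^{-1}b^{-\beta_{l'}},\qquad b^{\beta_l-\beta_{l'}},\qquad b^{\alpha_{l'}-\alpha_l},
\]
with $l\ne l'$ in the last two cases. Each of these is a nonempty reduced word that begins and ends with $b^{\pm1}$. So the factors $c_l^{\pm1}$ survive, and $z_1,\dots,z_p$ freely generate a free group. Therefore so do the elements $v_{r_0}^{-1}v_{r_l}$, $1\le l\le p$. After conjugation by $v_{r_0}^{-1}$, the left side of \eqref{eq:rel} is a word in these elements. The same is true for the $V_j$, with the same word. Hence the tuple is a solution for the $v_j$ if and only if it is a solution for the $V_j$.

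The two counts thus differ by $O_k(m^{k-1})$. By the free central limit theorem \cite{NS}, $m^{-1/2}\sum_jV_j$ converges in $*$-moments to a circular element $c$, and $cc^*$ has law $\mu$. This law has a density supported on $[0,4]$ and second moment $2$. Compact support turns convergence of moments into weak convergence.
\end{proof}

\subsection{Existence of small approximate solutions}

\begin{proposition}\label{prop:word}
For every $\eps>0$ there are $w\in\Gamma$ and $h\in\R\Gamma$ such that
\[
\norm h_2<\eps\qquad\text{and}\qquad\norm{D(w)h-1}_2<\eps .
\]
\end{proposition}

\begin{proof}
Let $\kappa>0$ and let $L$ be a positive integer. Put $e_L=\frac1L\sum_{l=0}^{L-1}a^l$. Then $1-e_L=(1-a)f_L$, where $f_L$ is a real polynomial in $a$ with $\norm{f_L}\le L$. Also $\norm{e_L}_4^4\le\norm{e_L}_2^2=1/L$. Define
\[
R=A_m^*(A_mA_m^*+\kappa m)^{-1},\qquad h'=f_LR .
\]
We have $\norm R\le1/(2\sqrt{\kappa m})$, so $\norm{h'}_2\le L/(2\sqrt{\kappa m})$.

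By \eqref{eq:Dw}, $D(w_m)h'-1=(A_mR-1)-A_me_LR$. The two terms satisfy
\[
\norm{A_mR-1}_2^2=\int\Big(\frac{\kappa}{t+\kappa}\Big)^2d\mu_m(t),\qquad\norm{A_me_LR}_2\le\norm{A_m}_4\norm{e_L}_4\norm R .
\]
Lemma \ref{lem:clt} therefore gives
\[
\limsup_{m\to\infty}\norm{D(w_m)h'-1}_2\le\Big(\int\Big(\frac{\kappa}{t+\kappa}\Big)^2d\mu(t)\Big)^{1/2}+\frac1{L^{1/4}\sqrt\kappa}.
\]
Since $\mu(\{0\})=0$, we can choose $\kappa$ so that the first term is less than $\eps/2$. Next choose $L$ so that the second is less than $\eps/2$. For large $m$, both required inequalities then hold for $w=w_m$ and $h'$.

Finally, $h'$ is a norm limit of elements of $\R\Gamma$, because $R$ is. Any sufficiently close $h\in\R\Gamma$ satisfies the same strict inequalities.
\end{proof}

\section{Construction of transport maps}\label{sec:transport}

\subsection{General construction of a flow}

\begin{definition}\label{def:small}
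Let $M'$ be a tracial $\mathrm C^*$-algebra containing $B_1*B_2$. A trace-preserving automorphism of $M'$ is \emph{$\eps$-small} if it fixes $B_2$ pointwise and agrees on $B_1$ with $\Ad u$, for some unitary $u\in M'$ with $\norm{u-1}\le\eps$.
\end{definition}

If $\beta$ and $\beta'$ are $\eps$-small and $\eps'$-small, with unitaries $u$ and $u'$, then $\beta\circ\beta'$ is $(\eps+\eps')$-small, with unitary $\beta(u')u$.

\begin{proposition}\label{prop:flow}
Let $\eta=\eta^\dagger\in\cB\otimes\cB$ and $\xi=\dv\eta$. Let $\delta\colon\cM\to\cM$ be the derivation with
\[
\delta(c)=\theta_\eta(c)\sh S\quad(c\in\cB),\qquad\delta(S)=-\xi .
\]
There is a one-parameter group $(\beta_t)_{t\in\R}$ of trace-preserving automorphisms of $M$ such that
\begin{equation}\label{eq:flow}
\frac d{dt}\beta_t(Q)=\beta_t(\delta(Q))\qquad(Q\in\cM),
\end{equation}
where the derivative is taken in norm. Each $\beta_t$ is $2|t|\norm\eta_\#$-small.
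\end{proposition}

\begin{proof}
\textbf{Step 1: $\tau\circ\delta=0$.} Let $Q=c_0Sc_1\cdots Sc_k$ with $c_j\in\cB$. We have
\[
\tau(\delta(Q))=\tau(\theta_\eta(Q)\sh S)-\tau(\partial_SQ\sh\xi).
\]
Write $\theta_\eta(c_j)=\sum c_j'\otimes c_j''$, with $c_j',c_j''\in\cB$, and read $Q$ cyclically. Choose an index $j$ and one of the $k$ letters $S$. Cutting the cyclic word at these two places leaves two arcs. The arc $U$ runs from $c_j''$ up to the chosen letter, and the arc $U'$ runs from just after that letter to $c_j'$.

In $\tau(\theta_\eta(Q)\sh S)$, apply \eqref{eq:SD} to the inserted letter $S$. The result is $\sum\tau(U)\tau(U')$, summed over all choices. In $\tau(\partial_SQ\sh\xi)$, one letter $S$ has been replaced by $\xi$. Applying \eqref{eq:div} to the rest of the cyclic word gives $\sum\tau(U')\tau(U)$, over the same choices. The two terms cancel.

\textbf{Step 2: a local flow.} Put $H=\eta\sh S$. Then $H$ and $\xi$ are self-adjoint, $\delta(c)=i[H,c]$ for $c\in B_1$, and $\delta$ vanishes on $B_2$. For a unitary $u\in M$ and a self-adjoint $Y\in M$, let $\pi_{u,Y}\colon\cM\to M$ be the $*$-homomorphism that is $\Ad u$ on $B_1$, is the identity on $B_2$, and sends $S$ to $Y$. Consider the system
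\begin{equation}\label{eq:ODE}
\dot u=i\,\pi_{u,Y}(H)\,u,\qquad\dot Y=-\pi_{u,Y}(\xi),\qquad(u_0,Y_0)=(1,S).
\end{equation}
Fix expressions for $H$ and $\xi$ as sums of words. Then $\pi_{u,Y}(H)$ and $\pi_{u,Y}(\xi)$ become polynomials in $u,u^*,Y$ with coefficients in $M$, and these make sense for all $u\in M$. Replace them by their self-adjoint parts, which changes nothing when $u$ is unitary. Now \eqref{eq:ODE} is a polynomial differential equation on the real Banach space $M\times M_{\mathrm{sa}}$. It has a unique solution on some interval $(-t_0,t_0)$, and this solution is real-analytic. Since $\dot u$ is $i$ times a self-adjoint element times $u$, each $u_t$ is unitary.

Put $\pi_t=\pi_{u_t,Y_t}$. The identity $\frac d{dt}\pi_t(Q)=\pi_t(\delta(Q))$ holds on generators by \eqref{eq:ODE}, and hence on $\cM$ by the Leibniz rule. So the $k$th derivative of the analytic function $t\mapsto\tau(\pi_t(Q))$ at $0$ is $\tau(\delta^k(Q))$. By Step 1 this vanishes for $k\ge1$. Thus $\tau\circ\pi_t=\tau$, and by Lemma \ref{lem:iso}, $\pi_t$ extends to an isometric trace-preserving endomorphism $\beta_t$ of $M$.

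\textbf{Step 3: the group law.} Checking on generators gives $\beta_s\circ\pi_{u,Y}=\pi_{\beta_s(u)u_s,\,\beta_s(Y)}$. Therefore $t\mapsto(\beta_s(u_t)u_s,\beta_s(Y_t))$ solves the equations in \eqref{eq:ODE} with initial value $(u_s,Y_s)$. By uniqueness, $\beta_s\circ\beta_t=\beta_{s+t}$ for $|s|,|t|<t_0/2$. In particular these maps are automorphisms, and they extend to a one-parameter group. Differentiating $\beta_t(\beta_s(Q))$ at $s=0$ gives \eqref{eq:flow} for all $t$.

Since $\delta|_{B_2}=0$, each $\beta_t$ fixes $B_2$. For all real $t$, define the unitary $u_t$ by the linear equation $\dot u_t=i\beta_t(H)u_t$, $u_0=1$. For $c\in B_1$, the derivative of $u_t^*\beta_t(c)u_t$ vanishes, so $\beta_t=\Ad u_t$ on $B_1$. Finally, $\norm{u_t-1}\le|t|\norm H\le2|t|\norm\eta_\#$ by Lemma \ref{lem:norm}(iii).
\end{proof}

\subsection{The case of a rotation}\label{sec:rot}

We first record a polynomial substitute for the kernel of the Hilbert transform.

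\begin{lemma}\label{lem:phi}
For every $\eps>0$ there is an odd real polynomial $\phi$ such that, for all $s\in[-2,2]$,
\[
\int\big|1-(t-s)\phi(t-s)\big|^2d\sigma(t)\le\eps^2,\qquad\Big|\,s-2\int\phi(s-t)\,d\sigma(t)\Big|\le\eps .
\]
\end{lemma}

\begin{proof}
For $r>0$, let $\phi_r(t)=t/(t^2+r^2)$. The density of $\sigma$ is at most $1/\pi$, so for $\phi_r$ the first integral is at most
\[
\frac1\pi\int_\R\frac{r^4}{(t^2+r^2)^2}\,dt=\frac r2 .
\]
Moreover $\int\phi_r(s-t)\,d\sigma(t)=\re G(s+ir)$, where $G(z)=(z-\sqrt{z^2-4})/2$ is the Cauchy transform of $\sigma$. This function is continuous on the closed upper half-plane, and $2\re G(s)=s$ on $[-2,2]$. So for small $r$, the function $\phi_r$ satisfies both bounds with $\eps/2$ in place of $\eps$. Now approximate $\phi_r$ uniformly on $[-4,4]$ by an odd real polynomial.
\end{proof}

\begin{proposition}\label{prop:rot}
For every $\eps>0$ there are a semicircular element $x\in B$ and an $\eps$-small automorphism $\beta$ of $M=B*\mathrm C^*(S)$ such that $\norm{\beta(x)-S}\le\eps$.
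\end{proposition}

\begin{proof}
It suffices to prove this with $24\eps$ in place of $\eps$ in the conclusion.

\textbf{Step 1: the tensor.} Take $\phi$ from Lemma \ref{lem:phi}, and write
\[
k(s,t):=-i\,\phi(t-s)=\sum_jp_j(s)q_j(t)
\]
as a finite sum with polynomials $p_j,q_j$. Let $C=1+\sum_j\norm{p_j}_\infty\norm{q_j}_\infty$, the suprema being over $[-2,2]$. The constant $C$ is fixed before we choose the word. By Proposition \ref{prop:word}, there are $w\in\Gamma$ and $h\in\R\Gamma$ such that, with $f=D(w)h-1$,
\[
\norm h_2\le\eps/C,\qquad\norm f_2\le\eps/C .
\]
Choose a semicircular element $y\in B_2$, and put
\[
x=wyw^*,\qquad K=\sum_jp_j(x)\otimes q_j(x),\qquad\eta=\eta_h\sh K .
\]
Then $x\in\cB$ is semicircular. Since $\phi$ is odd and real, $\overline{k(t,s)}=k(s,t)$. Hence $K^\dagger=K$ and $\eta^\dagger=\eta$. Lemmas \ref{lem:norm}(i) and \ref{lem:group} give
\begin{equation}\label{eq:eta}
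\norm\eta_\#\le C\norm h_2\le\eps .
\end{equation}

Write $\vartheta=\theta_{\eta_h}$. By Lemma \ref{lem:group}, $\vartheta(w)=i\eta_{1+f}w$, and so $\vartheta(w^*)=-iw^*\eta_{1+f}$. Also $\vartheta$ vanishes on $B_2$. For any polynomial $p$, the Leibniz rule applied to $p(x)=wp(y)w^*$ gives
\begin{equation}\label{eq:split}
\vartheta(p(x))=i\big(1\otimes p(x)-p(x)\otimes1\big)+E_p,\qquad E_p=i\big(\eta_fp(x)-p(x)\eta_f\big).
\end{equation}
The error satisfies
\begin{equation}\label{eq:Ep}
\norm{E_p}_\#\le2\norm p_\infty\eps/C .
\end{equation}

\textbf{Step 2: the velocity of $x$.} Let $\delta$ be the derivation attached to $\eta$ in Proposition \ref{prop:flow}. By \eqref{eq:mult}, $\theta_\eta(x)=\vartheta(x)\sh K$. The main term in \eqref{eq:split} contributes $i(Kx-xK)$. This is the tensor associated with the polynomial
\[
i(t-s)k(s,t)=(t-s)\phi(t-s).
\]
By Lemmas \ref{lem:norm}(iv) and \ref{lem:phi}, it lies within $\eps$ of $1\otimes1$ in the norm $\norm\cdot_\#$. By \eqref{eq:Ep} and Lemma \ref{lem:norm}(i), the error term contributes at most $4\eps$. Thus $\norm{\theta_\eta(x)-1\otimes1}_\#\le5\eps$, and Lemma \ref{lem:norm}(iii) gives
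\begin{equation}\label{eq:dx}
\norm{\delta(x)-S}\le10\eps .
\end{equation}

\textbf{Step 3: the velocity of $S$.} Since $\dv\eta_h=0$, Lemma \ref{lem:div}(ii) gives
\[
\dv\eta=-\sum_j\Big(q_j(x)\,(\tau\otimes\id)\big(\vartheta(p_j(x))\big)+(\id\otimes\tau)\big(\vartheta(q_j(x))\big)\,p_j(x)\Big).
\]
Insert \eqref{eq:split}. By \eqref{eq:Ep} and Lemma \ref{lem:norm}(ii), the error terms have total norm at most $4\eps$. Abbreviating $p_j(x),q_j(x)$ to $p_j,q_j$, the main terms give
\begin{align*}
-i\sum_j\Big(q_j\big(p_j-\tau(p_j)\big)+\big(\tau(q_j)-q_j\big)p_j\Big)
&=-i\int\big(k(x,t)-k(t,x)\big)\,d\sigma(t)\\
&=2\int\phi(x-t)\,d\sigma(t).
\end{align*}
By Lemma \ref{lem:phi}, this lies within $\eps$ of $x$. Since $\delta(S)=-\dv\eta$, we obtain
\begin{equation}\label{eq:dS}
\norm{\delta(S)+x}\le5\eps .
\end{equation}

\textbf{Step 4: a quarter turn.} Put $z=x+iS$. By \eqref{eq:dx} and \eqref{eq:dS}, $\norm{\delta(z)+iz}\le15\eps$. The automorphisms $\beta_t$ of Proposition \ref{prop:flow} are isometric, so
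\[
\Big\lVert\frac d{dt}\big(e^{it}\beta_t(z)\big)\Big\rVert=\norm{\beta_t(\delta(z)+iz)}\le15\eps .
\]
Integrating over $[0,\pi/2]$ gives $\norm{\beta_{\pi/2}(z)+iz}\le24\eps$. The self-adjoint part of $\beta_{\pi/2}(z)+iz$ is $\beta_{\pi/2}(x)-S$, so this also has norm at most $24\eps$. By \eqref{eq:eta}, the automorphism $\beta_{\pi/2}$ is $\pi\eps$-small.
\end{proof}

\subsection{Passage to the limit}

The next lemma is the usual one-sided intertwining argument of Elliott (compare \cite[\S2.3]{Ror}), with general automorphisms in place of inner ones.

\begin{lemma}\label{lem:inter}
Let $B\subset M$ be separable $\mathrm C^*$-algebras, and let $\cG_1,\cG_2,\dots$ be sets of automorphisms of $M$. Suppose that for every $k$, every $r>0$, and all finite sets $F\subset B$ and $G\subset M$, there is $\beta\in\cG_k$ with
\[
\norm{\beta(z)-z}<r\quad(z\in F),\qquad\dist(z,\beta(B))<r\quad(z\in G).
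\]
Then there are $\beta_k\in\cG_k$ such that $\gamma_k=\beta_1\circ\dots\circ\beta_k$ converges pointwise on $B$ to an isomorphism $\gamma\colon B\to M$.
\end{lemma}

\begin{proof}
Let $(c_j)$ and $(z_j)$ be dense sequences in $B$ and $M$, and let $\gamma_0=\id$. We choose $\beta_k$ and elements $c_{j,k}\in B$, $j\le k$, recursively. Let $F_k$ consist of $c_1,\dots,c_k$ and all $c_{j,l}$ with $j\le l<k$. By hypothesis we can arrange that
\[
\norm{\beta_k(z)-z}<2^{-k}\quad(z\in F_k),\qquad\norm{\beta_k(c_{j,k})-\gamma_{k-1}^{-1}(z_j)}<2^{-k}\quad(j\le k).
\]
Then $\norm{\gamma_k(z)-\gamma_{k-1}(z)}<2^{-k}$ on $F_k$. So $\gamma_k$ converges pointwise on $B$ to an isometric $*$-homomorphism $\gamma$. For $k\ge j$,
\[
\norm{\gamma(c_{j,k})-z_j}\le\sum_{l>k}2^{-l}+\norm{\gamma_k(c_{j,k})-z_j}\le2^{1-k}.
\]
The range of $\gamma$ is thus dense, and it is closed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
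Put $B=B_1*B_2$ and $M_n=B*\cS_n$. We claim the following.
\begin{quote}
$(\ast)$ For every finite $G\subset M_n$ and every $r>0$, there is an $r$-small automorphism $\beta$ of $M_n$ with $\dist(z,\beta(B))<r$ for all $z\in G$.
\end{quote}

Suppose first that $n=1$. By density we may assume $G\subset\cM$. Fix an expression of each $z\in G$ as a sum of words in $B_1$, $B_2$ and $S$. Take $x$ and $\beta$ from Proposition \ref{prop:rot}, with a tolerance $r'\le r$. Let $z'\in B$ be obtained from $z$ by replacing each $S$ with $x$. Then $\beta(z')$ is obtained from $z$ by replacing each letter $c\in B_1$ with $ucu^*$ and each $S$ with $\beta(x)$. Here $\norm{u-1}\le r'$, $\norm{\beta(x)-S}\le r'$, and $\norm{\beta(x)}=2$. Hence $\norm{\beta(z')-z}\le C_Gr'$, where $C_G$ depends only on the fixed expressions. Taking $r'$ small proves $(\ast)$.

For finite $n\ge2$ we use induction. Apply the case $n=1$ to the pair $B_1$ and $B_2*\cS_{n-1}$. This gives an $(r/2)$-small automorphism $\beta'$ of $M_n$ and, for each $z\in G$, an element $z'\in M_{n-1}$ with $\norm{z-\beta'(z')}<r/2$. The induction hypothesis gives an $(r/2)$-small automorphism $\beta''$ of $M_{n-1}$ with $\dist(z',\beta''(B))<r/2$ for all these $z'$. Extend $\beta''$ to $M_n$ by fixing the last semicircular variable. Then $\beta'\circ\beta''$ satisfies $(\ast)$.

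For $n=\infty$, approximate $G$ by a subset of some $M_l$ with $l$ finite, and extend the resulting automorphism in the same way. This proves $(\ast)$ in all cases.

If $z\in\cB$, then $\norm{\beta(z)-z}\le C_zr$ for every $r$-small $\beta$. By density, $r$-small automorphisms are uniformly close to the identity on any given finite subset of $B$ once $r$ is small. So $(\ast)$ verifies the hypothesis of Lemma \ref{lem:inter}, with $\cG_k$ the set of $2^{-k}\eps$-small automorphisms of $M_n$.

The resulting isomorphism $\gamma\colon B\to M_n$ preserves the trace and fixes $B_2$. Let $u_k$ be the unitary associated with $\beta_k$ in Definition \ref{def:small}. On $B_1$ we have $\gamma_k=\Ad U_k$, where $U_0=1$ and $U_k=\gamma_{k-1}(u_k)U_{k-1}$. Since $\norm{U_k-U_{k-1}}\le2^{-k}\eps$, the $U_k$ converge in norm to a unitary $u$ with $\norm{u-1}\le\eps$, and $\gamma=\Ad u$ on $B_1$. Thus $uB_1u^*=\gamma(B_1)$ and $B_2=\gamma(B_2)$ are free and generate $M_n$.
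\end{proof}

\section{Proofs of corollaries}\label{sec:cor}

\subsection{Proof of the isomorphism of the semicircular algebras (Theorem \ref{thm:semi})}

For $d=2$, take $u=1$. For $d>2$, apply Theorem \ref{thm:main} with $B_1=\mathrm C^*(s_1)$, $B_2=\mathrm C^*(s_2)$ and $n=d-2$. Both algebras contain Haar unitaries, as noted in \S\ref{sec:def}. By Lemma \ref{lem:iso}, the algebra generated by $us_1u^*$ and $s_2$ is isomorphic to $\cS_2$. \qed

\subsection{Proof of the absorption of the Jiang--Su algebra (Theorem \ref{thm:cor}(i))}

We use the following result of Robert \cite[\S6.3]{Rob}, which rests on \cite{Avi,DHR} and on a strict comparison theorem of R\o rdam. Let $A$ be the reduced free product of an infinite sequence of tracial $\mathrm C^*$-algebras, each containing a Haar unitary. Then $\cZ$ embeds unitally in $A$, and any two unital embeddings are approximately unitarily equivalent. The algebra $\cZ$ itself contains a Haar unitary, since its trace is diffuse \cite{Thi}.

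We first recall why there is a trace-preserving isomorphism
\begin{equation}\label{eq:Z}
\cS_\infty\cong\cS_\infty*\cZ .
\end{equation}
We check the hypothesis of Lemma \ref{lem:inter} for $\cS_\infty\subset\cS_\infty*\cZ$, with each $\cG_k$ the group of trace-preserving automorphisms. We may assume that $F\subset\cS_l$ and that $G$ consists of polynomials in $\cS_l$ and $\cZ$, for some finite $l$. Write $\cS_\infty=\cS_l*\cS'$ and choose a unital embedding $\iota\colon\cZ\to\cS'$. There is a unitary $v\in\cS'*\cZ$ such that $v\iota(z)v^*$ is as close as we like to $z$, for the finitely many $z\in\cZ$ that occur in $G$. The automorphism $\beta=\id_{\cS_l}*\Ad v$ fixes $F$, and $\beta(\cS_\infty)$ contains both $\cS_l$ and $v\iota(\cZ)v^*$. So $G$ is as close as we like to $\beta(\cS_\infty)$, and \eqref{eq:Z} follows.

All our isomorphisms preserve traces, so they may be applied inside free products. With $B=B_1*B_2$, Theorem \ref{thm:main} and \eqref{eq:Z} give
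\[
B*\cZ\cong B*\cS_\infty*\cZ\cong B*\cS_\infty\cong B .
\]
For finite $d\ge2$, they give $\cZ^{*d}\cong\cZ^{*d}*\cS_\infty\cong\cS_\infty$. Finally, $\cZ^{*\infty}=(\cZ*\cZ)^{*\infty}\cong\cS_\infty$. Theorem \ref{thm:semi} identifies all these algebras with $\cS_2$. \qed

\subsection{Proof of the transport between GUE tuples (Theorem \ref{thm:cor}(ii))}

Let $s=(s_1,\dots,s_d)$. By Theorem \ref{thm:semi}, $\cS_d$ is also generated by a free semicircular $d'$-tuple $s'$. Evaluation at $s$ and at $s'$ gives surjective $*$-homomorphisms from $\cU_d$ and $\cU_{d'}$ onto $\cS_d$. Self-adjoint elements lift to self-adjoint elements of the same norm. So there are tuples $T$ and $T'$ of self-adjoint elements of norm at most $2$ with $T(s)=s'$ and $T'(s')=s$.

Almost surely, $\norm{F(X^N)}\to\norm{F(s)}$ and $\operatorname{tr}_NF(X^N)\to\tau(F(s))$ for every polynomial $F$, where $\operatorname{tr}_N$ is the normalized trace \cite{HT}. In particular, $\norm{X_j^N}\le3$ for large $N$, and both limits extend by density to all $F\in\cU_d$. Apply them to polynomials in $T$ to get strong convergence of $T(X^N)$ to $s'$. Apply them to $T_j'\circ T-X_j\in\cU_d$, which vanishes at $s$, to get the last assertion. \qed

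\end{document}
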